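\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\e}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The steady Navier--Stokes problem around rotating plane obstacles:
existence and asymptotics without smallness or symmetry%
\footnote{{\it Mathematics Subject Classification}: 35Q30, 76D03, 76D05, 76U05.
{\it Key words}: plane exterior domains, stationary Navier--Stokes equations,
rotating obstacle, flux problem, behaviour at infinity.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
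\maketitle

\begin{abstract}
We consider the steady Navier--Stokes equations outside finitely many plane
Lipschitz bodies which perform a rigid motion with nonzero angular velocity.
We prove that a solution vanishing at infinity exists at every Reynolds number.
No symmetry is assumed, and the boundary fluxes are arbitrary, apart from one
value of their sum. The solution decays like $|x|^{-1}$ and its vorticity decays
exponentially. The same asymptotics holds for every solution with finite
Dirichlet integral, under a sharp lower bound on the total flux.
\end{abstract}

\section{Introduction}

The subject of this paper is the problem
\begin{equation}\label{NS}
\left\{\begin{array}{rcll}
-\nu\Delta u+\big((u-V)\cdot\nabla\big)u+\alpha u^\perp+\nabla p&=&f&\text{in }\Omega,\\[3pt]
\dv u&=&0&\text{in }\Omega,\\[3pt]
u&=&a&\text{on }\partial\Omega,\\[3pt]
\lim\limits_{|x|\to\infty}u(x)&=&0&
\end{array}\right.
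\end{equation}
in a plane exterior domain
\begin{equation}\label{Om}
\Omega=\R^2\setminus\bigcup_{j=1}^N\overline\Omega_j,\qquad N\ge1 .
\end{equation}
The bodies $\Omega_j$ are bounded domains with connected Lipschitz boundaries
$\Gamma_j$ and disjoint closures. They move together with the velocity
\[
V(x)=\xi+\alpha x^\perp,\qquad \xi\in\R^2,\quad\alpha\in\R,\quad x^\perp=(-x_2,x_1),
\]
and $u$ is the absolute velocity of the fluid, written in the moving frame.
Further, $p$ is the pressure, $\nu>0$ is the viscosity and $f$ is the body force.
Adherence to the bodies corresponds to $a=V$. For general $a$ put
\[
\F_j=\int_{\Gamma_j}a\cdot n\,ds\quad(j=1,\dots,N),\qquad
\F_0=-\sum_{j=1}^N\F_j,
\]
where the unit normal $n$ points out of $\Omega$. Thus $\F_0$ is the flux towards
infinity. We look for solutions with
\begin{equation}\label{D}
\int_\Omega|\nabla u|^2\,dx<\infty .
\end{equation}

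Two difficulties in the exterior problem go back to J.~Leray \cite{Leray}. The first
concerns the fluxes, since his a priori estimate requires all $\F_j$ to vanish.
M.~Korobkov, K.~Pileckas and R.~Russo removed this restriction in bounded plane and
axially symmetric domains \cite{KPRann} (see also \cite{KPRbook}, and \cite{Zhang} for
Lipschitz boundaries). They did the same in axially symmetric exterior domains of
$\R^3$ \cite{KPR3d} and in a class of symmetric plane exterior domains \cite{KPRsym}.
For general plane exterior domains, with $\alpha=0$ and $\F_0=0$, they found a solution
of $(\ref{NS}_{1})$--$(\ref{NS}_3)$ satisfying \eqref{D}, see \cite{KPRjde}.

The second difficulty is the condition at infinity, which in the plane is not
controlled by \eqref{D}. For $\alpha=0$ and small $\xi\ne0$ it was overcome by R.~Finn
and D.~R.~Smith \cite{FS}. At large Reynolds numbers the existence of a plane flow past
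a translating body is still unknown, in spite of the work of D.~Gilbarg and
H.~Weinberger \cite{GW}, C.~Amick \cite{Amick88} and many others; see \cite{KR,KZ}.
The rate of decay is a further question. Even in $\R^3$, for a body at rest in a fluid
at rest at infinity, the rate $|x|^{-1}$ is known in general only for small data (see
the discussion in \cite{KPR3d}).

T.~Hishida \cite{Hishida} discovered that the Stokes paradox disappears when
$\alpha\ne0$. On this basis M.~Higaki, Y.~Maekawa and Y.~Nakahara \cite{HMN} solved
\eqref{NS} for a slowly rotating body and a small force, and T.~Hishida and M.~Kyed
\cite{HK} studied the asymptotic structure of small solutions. Fast rotation was
treated for a disc, near the explicit circular flow, in \cite{HW,GHM}. These results
are perturbative. Our main theorem has no such restriction.

\begin{theo}\label{T1}
Let $\Omega$ be a domain \eqref{Om}, $\nu>0$, $\xi\in\R^2$ and $\alpha\ne0$. Let
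$f\in L^2(\Omega)$ have bounded support, and let $a\in W^{1/2,2}(\partial\Omega)$ satisfy
$\F_0\ne-4\pi\nu$. Then \eqref{NS} has a weak solution satisfying \eqref{D}. Moreover,
there are $\gamma\in\R$ and $\delta>0$ such that
\begin{equation}\label{As}
u(x)=\frac{\F_0}{2\pi}\,\frac{x}{|x|^2}+\gamma\,\frac{x^\perp}{|x|^2}+O(|x|^{-2}),
\qquad \curl u(x)=O(e^{-\delta|x|})
\end{equation}
as $|x|\to\infty$.
\end{theo}

The second theorem plays for \eqref{NS} the role of K.~I.~Babenko's theorem
\cite{Babenko} on flows past a translating body in $\R^3$.

\begin{theo}\label{T2}
Let $\alpha\ne0$, let $f\in L^2(\Omega)$ have bounded support, and let
$\F_0\ge-2\pi\nu$. Then every weak solution $u$ of $(\ref{NS}_{1})$--$(\ref{NS}_3)$
satisfying \eqref{D} has a finite limit $u_0$ at infinity, and \eqref{As} holds for
$u-u_0$.
\end{theo}

\begin{cor}\label{C1}
Let $\alpha\ne0$ and $f=0$.

{\rm(i)} If $a=V$, then \eqref{NS}, \eqref{D} is solvable for every $\nu>0$. Every
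solution satisfies \eqref{As} with $\F_0=0$ and $\alpha\gamma>0$. In particular, the
rate $|x|^{-1}$ is exact.

{\rm(ii)} If $a=0$, then $u=0$ is the only solution of \eqref{NS}, \eqref{D}.
\end{cor}

\begin{rem}
If all fluxes vanish, then $u-V$ has a stream function and the Coriolis force is a
gradient, so $u-V$ solves the classical steady Navier--Stokes system. Hence
Corollary~\ref{C1}(i) solves the problem of flow past a fixed obstacle at all Reynolds
numbers, provided that the velocity prescribed at infinity is a rigid field with nonzero
vorticity. For $\alpha=0$ and $\xi=0$, statement (ii) is a conjecture of Amick
\cite{Amick88}.
\end{rem}

\begin{rem}
The bound on $\F_0$ in Theorem~\ref{T2} is sharp. For $\xi=0$ and any $\alpha$, Hamel's
flows $\kappa x/|x|^2+|x|^{\kappa/\nu}x^\perp$ solve the equations with $f=0$ outside a
disc, and $\F_0=2\pi\kappa$. If $-2\nu<\kappa<-\nu$, they satisfy \eqref{D} and tend to
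zero more slowly than $|x|^{-1}$.
\end{rem}

To our knowledge, Theorem~\ref{T1} is the first result giving a steady plane flow with
the prescribed behaviour at infinity around a moving body of arbitrary shape, with
adherence on the boundary, at an arbitrary Reynolds number. It does not settle the case
of pure translation $\alpha=0$, because our decay estimates degenerate as $\alpha\to0$.
It also says nothing on the flux problem in $\R^3$ without symmetry. We do not know
whether the value $\F_0=-4\pi\nu$ is truly exceptional. At this value a potential vortex
carries no flux of angular momentum, and Lemma~\ref{Lcirc} is not available.

The proof uses invading domains. On the outer circle we prescribe the normal velocity
and require the \emph{vorticity} to vanish. The argument principle then shows that the
vorticity and the normalized total head pressure have zeros on every large circle
(Lemma~\ref{Lzero}). This is a topological version of the monotonicity of the head
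pressure along the curves of zero vorticity, which was exploited in \cite{Amick88}.

These zeros are used twice. The zeros of the head pressure allow us to treat infinity
as one more boundary component in Leray's argument by contradiction
(Sections~\ref{S3}--\ref{S5}). The idea of estimating the gradient of the head pressure
just below its largest boundary value is taken from \cite{KPRann,KPR3d}. We implement
it with a single test function and, as in \cite{KLW}, without Bernoulli's law. The zeros
of the vorticity give a Poincar\'e inequality on circles. Since rotation controls the
angular derivative of the vorticity, this leads to exponential decay for data of any size
(Section~\ref{S6}).

\section{Notations and preliminary results}

Dividing $u,a,V$ by $\nu$ and $p,f$ by $\nu^2$, we may assume that $\nu=1$. Since
$\alpha\neq0$, a shift of the origin makes $\xi=0$; it does not affect \eqref{As}. Put
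\[
\kappa=\frac{\F_0}{2\pi},\qquad \sigma(x)=\kappa\frac{x}{|x|^2}.
\]
We write $B_\rho=\{|x|<\rho\}$, $S_\rho=\partial B_\rho$ and
$\Omega_\rho=\Omega\cap B_\rho$. Polar coordinates are $r,\theta$, the polar components
of a field $w$ are $w_r,w_\theta$, and $\overline\varphi(r)$ is the mean value of
$\varphi$ over $S_r$. Fix $R_0\ge5$ such that $B_{R_0-3}$ contains the closures of the
bodies and the support of $f$.

A \emph{weak solution} is a solenoidal field $u\in W^{1,2}_\loc(\overline\Omega)$ with
trace $a$ which satisfies $(\ref{NS}_1)$ in the sense of distributions for some $p$. It is
smooth outside the support of $f$. With
\[
\nabla^\perp=(-\partial_2,\partial_1),\qquad
\omega=\curl u=\partial_1u_2-\partial_2u_1,\qquad
P=p+\tfrac12|u|^2-V\cdot u,
\]
equation $(\ref{NS}_1)$ is equivalent to
\begin{equation}\label{rot}
\nabla P=\nabla^\perp\omega-\omega\,(u-\alpha x^\perp)^\perp+f .
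\end{equation}
We call $P$ the total head pressure.

\subsection{Extension of the boundary values}

\begin{lem}
There is a solenoidal field $A\in W^{1,2}_\loc(\overline\Omega)\cap C^\infty(\Omega)$
with trace $a$ such that $A=\sigma$ for $r\ge R_0-1$.
\end{lem}

\begin{proof}
The data $a$ on $\partial\Omega$ and $\sigma$ on $S_{R_0}$ have zero total flux. Let $A'$
solve the homogeneous Stokes system in $\Omega_{R_0}$ with these data. For $r>R_0-3$ the
field $A'-\sigma$ has zero flux through circles, so it equals $\nabla^\perp\varphi$.
Replace $A'$ there by $\sigma+\nabla^\perp(\chi\varphi)$, where $\chi$ is smooth, equals
$1$ for $r\le R_0-2$ and vanishes for $r\ge R_0-1$.
\end{proof}

\subsection{Sobolev functions on curves}

Moving $\Gamma_j$ into $\Omega$ along a smooth transversal vector field, we obtain closed
Lipschitz curves $\Gamma_j^h$, $0\le h\le h_0$, with $\Gamma_j^0=\Gamma_j$. They give
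bi-Lipschitz coordinates in a collar of $\Gamma_j$. Let $C_s$, $s_1<s<s_2$, be such a
family of curves, or a family of circles $S_s$ with $R_0\le s_1<s_2<\infty$, and let $Q$
be their union. The one-dimensional Sobolev inequality, applied to $\varphi^2$, gives
\begin{equation}\label{curves}
\int_{s_1}^{s_2}\max_{C_s}|\varphi|^2\,ds\le
C\int_Q\big(|\varphi|^2+|\varphi||\nabla\varphi|\big)\,dx
\qquad\forall\varphi\in W^{1,3/2}(Q).
\end{equation}
Recall that $W^{1,3/2}(Q)$ is compactly embedded in $L^3(Q)$. We also need Hardy's
inequalities (see, e.g., \cite{Galdi}): if $v=0$ on $\partial\Omega$, then
\begin{equation}\label{Hardy}
\int_{\Omega_{R_0}}\frac{|v|^2}{\dist(x,\partial\Omega)^2}\,dx
+\int_{r>R_0}\frac{|v|^2}{r^2\ln^2r}\,dx\le C\int_\Omega|\nabla v|^2\,dx .
\end{equation}

\subsection{A fact from complex analysis}

\begin{lem}\label{Lsim}
Let $H$ be a complex-valued Lipschitz function on a closed annulus $\overline Q$, and let
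$|\bar\partial H|\le C|H|$. If $H$ has a zero in $Q$ and none on $\partial Q$, then
$\deg(H,Q,0)>0$.
\end{lem}

\begin{proof}
By the similarity principle \cite{Vekua}, $H=e^sH_0$, where $s$ is continuous on
$\overline Q$ and $H_0$ is holomorphic in $Q$. The degree equals the number of zeros of
$H_0$.
\end{proof}

\section{Leray's argument ``reductio ad absurdum''}\label{S3}

\subsection{The truncated problems}

For $R>2R_0$ let
\[
H_R=\{w\in W^{1,2}(\Omega_R):\ \dv w=0,\ \ w|_{\partial\Omega}=0,\ \ w\cdot n|_{S_R}=0\}.
\]
Integration by parts gives
\[
\int_{\Omega_R}(\curl w)^2\,dx=\int_{\Omega_R}|\nabla w|^2\,dx+\frac1R\int_{S_R}|w|^2\,ds
\qquad\forall w\in H_R,
\]
so we may take $\|\curl w\|_{L^2}$ as the norm in $H_R$. Let $(\lambda,\beta)$ run over
the path
\[
\Lambda=\{(\lambda,0):0\le\lambda\le1\}\cup\{(1,s\alpha):0\le s\le1\}.
\]
Thus the nonlinearity is switched on first and the rotation afterwards, and
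$\lambda\beta=\beta$ on $\Lambda$. For $w\in H_R$ put
\[
u=A+w,\qquad\omega=\curl u,\qquad b=A-\beta x^\perp,\qquad U=\lambda(w+b).
\]
The truncated problem consists in finding $w\in H_R$ such that
\begin{equation}\label{trunc}
\int_{\Omega_R}\omega\curl\eta\,dx+\int_{\Omega_R}\omega\,U^\perp\cdot\eta\,dx
=\int_{\Omega_R}f\cdot\eta\,dx\qquad\forall\eta\in H_R .
\end{equation}

For every solution there is $P\in L^2(\Omega_R)$ with
\begin{equation}\label{PR}
\nabla P=\nabla^\perp\omega-\omega U^\perp+f .
\end{equation}
Interior regularity for the Stokes system gives $u\in W^{2,2}_\loc(\Omega_R)$ and
$P\in W^{1,2}_\loc(\Omega_R)$. Now take $\eta=\nabla^\perp\varphi$, where $\varphi$ is
smooth and vanishes on $S_R$ and for $r\le R_0-1$. Then
$\int\omega(\Delta\varphi+U\cdot\nabla\varphi)\,dx=0$. The normal derivative of $\varphi$
on $S_R$ is arbitrary, so this is the very weak form of
\begin{equation}\label{vort}
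\Delta\omega=U\cdot\nabla\omega\quad(R_0-1<r<R),\qquad\omega=0\quad\text{on }S_R.
\end{equation}
In the same annulus $w=\nabla^\perp\psi$, where $\Delta\psi=\omega$ and $\psi$ is constant
on $S_R$. By regularity for these two Dirichlet problems, $u$ and $P$ are smooth for
$R_0-1<r\le R$. We always normalize $P$ by
\[
\overline P(R)=0 .
\]

\begin{prop}\label{Papriori}
Let $\kappa\ne-2$. There are $R_1$ and $C$ such that $\|\curl w\|_{L^2(\Omega_R)}\le C$ for
every solution of \eqref{trunc} with $R\ge R_1$ and $(\lambda,\beta)\in\Lambda$.
\end{prop}

The proof is completed in Section~\ref{S5}. We first record the properties of the
solutions in the annulus $R_0\le r\le R$.

\subsection{The vorticity and the head pressure on circles}

\begin{lem}\label{Lzero}
For every solution of \eqref{trunc} and every $\rho\in[R_0,R]$, each of the functions
$\omega$ and $P$ has a zero on $S_\rho$.
\end{lem}

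\begin{proof}
This is clear for $\rho=R$, so let $\rho<R$. Identify $\R^2$ with $\mathbb C$, and put
$H_t=\omega+i(P-t)$ for $t\in\R$. By \eqref{PR},
\[
|\bar\partial H_t|=\tfrac12|\nabla P-\nabla^\perp\omega|=\tfrac12|U||\omega|\le C|H_t| .
\]
The function $H_t$ is purely imaginary on $S_R$. Hence the formula
$H_t(z)=-\overline{H_t(R^2/\bar z)}$ extends it to a Lipschitz function on the closure of
$Q=\{\rho<|z|<R^2/\rho\}$, and the inequality $|\bar\partial H_t|\le C|H_t|$ is preserved.

Suppose that $S_\rho$ contains no point where $\omega=0$ and $P\ge0$. Then $H_t\ne0$ on
$\partial Q$ for all $t\ge0$. For large $t$ there are no zeros in $\overline Q$, so
$\deg(H_0,Q,0)=0$. But $H_0$ has a zero on $S_R\subset Q$, because $\overline P(R)=0$.
This contradicts Lemma~\ref{Lsim}. Thus $S_\rho$ contains a point where $\omega=0$ and
$P\ge0$. Using $t\le0$, we find in the same way a point of $S_\rho$ where $P\le0$. It
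remains to use the continuity of $P$.
\end{proof}

Define
\[
\ell(r)=r\,\overline{w_\theta}(r),\qquad m(r)=r^2\,\overline{w_rw_\theta}(r).
\]

\begin{lem}\label{Lid}
For every solution of \eqref{trunc} and every $\rho\in[R_0,R]$,
\begin{align}
(2+\lambda\kappa)\big(\ell(R)-\ell(\rho)\big)&=\lambda m(\rho)-\rho^2\overline\omega(\rho),
\label{torque}\\
\frac{\lambda}{2\pi}\int_{\rho<r<R}\omega\,b^\perp\cdot w\,dx
&=-\kappa\overline P(\rho)+\kappa\beta\big(\ell(R)-\ell(\rho)\big)-\beta m(\rho).
\label{outer}
\end{align}
\end{lem}

\begin{proof}
For $r\ge R_0$ we have $\omega=\curl w$ and $\dv w=0$. This gives
\[
\ell'=r\overline\omega,\qquad m'=r^2\,\overline{\omega w_r}.
\]
Taking the mean values of the two polar components of \eqref{PR}, we get
\[
\overline P'=\lambda\,\overline{\omega w_\theta}-\beta\ell',\qquad
\overline\omega'=\lambda\,\overline{\omega w_r}+\lambda\kappa\,\overline\omega/r .
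\]
The second equation says that $r^2\overline\omega-(2+\lambda\kappa)\ell-\lambda m$ is
constant. Since $\overline\omega(R)=m(R)=0$, we obtain \eqref{torque}. Next,
$b^\perp\cdot w=\kappa w_\theta/r+\beta rw_r$. By the first equation, the left-hand side of
\eqref{outer} equals $\int_\rho^R(\kappa\overline P'+\kappa\beta\ell'+\beta m')\,dr$, which
is its right-hand side.
\end{proof}

\subsection{The normalized sequence}

Assume that Proposition~\ref{Papriori} is false. Then there are solutions $w_k$ of
\eqref{trunc}, with parameters $R_k,\lambda_k,\beta_k$, such that
\[
R_k\to\infty,\qquad J_k=\|\curl w_k\|_{L^2(\Omega_{R_k})}\to\infty .
\]
All quantities associated with $w_k$ carry the index $k$, and we pass to subsequences
without relabelling. We may assume that $(\lambda_k,\beta_k)\to(\lambda,\beta)$, and that
either all $\beta_k=0$ or all $\lambda_k=1$. Put
\[
v_k=w_k/J_k,\qquad\Phi_k=P_k/J_k^2 .
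\]

\begin{lem}\label{Llim}
There are $v$ and $\Phi$ such that $v_k\rightharpoonup v$ in
$W^{1,2}_\loc(\overline\Omega)$ and $\Phi_k\rightharpoonup\Phi$ in
$W^{1,3/2}_\loc(\Omega)$. They satisfy $\|\nabla v\|_{L^2(\Omega)}\le1$,
$\Phi\in W^{1,3/2}_\loc(\overline\Omega)$ and
\begin{equation}\label{Euler}
\nabla\Phi=-\lambda(\curl v)\,v^\perp,\qquad\dv v=0,\qquad v|_{\partial\Omega}=0 .
\end{equation}
Moreover, $\Phi_k\to\Phi$ uniformly on $\Gamma_j^h$ for almost all $h$, and on $S_\rho$ for
almost all $\rho>R_0$. The function $\Phi$ has a zero on $S_\rho$ for almost all
$\rho>R_0$.
\end{lem}

\begin{proof}
We have $\|\nabla v_k\|_{L^2}\le1$ and $v_k=0$ on $\partial\Omega$. Hence, for each $\rho$,
the $v_k$ are bounded in $W^{1,2}(\Omega_\rho)$, and the fields
$F_k=J_k^{-2}(f-\omega_kU_k^\perp)$ are bounded in $L^{3/2}(\Omega_\rho)$. By \eqref{PR},
\[
\nabla\Phi_k=J_k^{-2}\nabla^\perp\omega_k+F_k,\qquad\Delta\Phi_k=\dv F_k .
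\]
The first relation bounds $\Phi_k$, minus its mean value, in $L^2(\Omega_\rho)$. The second
then bounds $\nabla\Phi_k$ in $L^{3/2}_\loc(\Omega)$. By Lemma~\ref{Lzero},
$\max_{S_r}|\Phi_k|\le\int_{S_r}|\nabla\Phi_k|\,ds$ for $r\ge R_0$, so the mean values are
bounded too. This gives the weak convergence.

Since $v_k\to v$ in $L^6(\Omega_\rho)$, we can pass to the limit and obtain \eqref{Euler}.
Its first equation shows that $\Phi\in W^{1,3/2}(\Omega_\rho)$. Uniform convergence on
almost all curves follows, for a diagonal subsequence, from \eqref{curves} with
$\varphi=\Phi_k-\Phi$. The last assertion now follows from Lemma~\ref{Lzero}.
\end{proof}

\section{Euler equation}\label{S4}

The constancy of the Euler pressure on boundary components is classical
\cite{KP,Amick84}. We need it in a form which includes infinity. Put $c_0=0$.

\begin{lem}\label{Lgood}
The trace of $\Phi$ on $\Gamma_j$ is a constant $c_j$, $j=1,\dots,N$. For every $\e>0$
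there are arbitrarily small $h$ and arbitrarily large $\rho$ such that
\begin{equation}\label{good}
\max_{\Gamma_j^h}|\Phi-c_j|<\e\quad(j=1,\dots,N),\qquad\max_{S_\rho}|\Phi|<\e,
\end{equation}
and such that the same inequalities hold for $\Phi_k$ when $k$ is large.
\end{lem}

\begin{proof}
By \eqref{Euler}, \eqref{Hardy} and the Cauchy inequality,
\[
\int_0^{h_0}\frac{dh}{h}\sum_{j=1}^N\int_{\Gamma_j^h}|\nabla\Phi|\,ds
+\int_{R_0}^\infty\frac{d\rho}{\rho\ln\rho}\int_{S_\rho}|\nabla\Phi|\,ds<\infty .
\]
Neither of the two weights is integrable. Hence, avoiding any given sets of measure zero,
we can find $h_i\to0$ and $\rho_i\to\infty$ such that the oscillations of $\Phi$ on
$\Gamma_j^{h_i}$ and on $S_{\rho_i}$ tend to zero. In the collar coordinates, the traces on
$\Gamma_j^{h_i}$ converge in $L^1$ to the trace on $\Gamma_j$. Therefore this trace is
constant, and the convergence is uniform. On $S_{\rho_i}$ the function $\Phi$ has a zero.
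This proves \eqref{good}. The assertion on $\Phi_k$ follows from Lemma~\ref{Llim}.
\end{proof}

The next lemma is the only place where the assumption $\kappa\ne-2$ is used.

\begin{lem}\label{Lcirc}
For every fixed $\rho\ge R_0$,
\[
|\beta_k|\big(|m_k(\rho)|+|\ell_k(\rho)|+|\ell_k(R_k)|\big)=o(J_k^2).
\]
\end{lem}

\begin{proof}
There is nothing to prove if all $\beta_k=0$. Let all $\lambda_k=1$. By \eqref{Euler},
\[
\dv\big((x^\perp\cdot v)\,v-\tfrac12|v|^2x^\perp\big)=(\curl v)\,v^\perp\cdot x^\perp
=-\dv(\Phi x^\perp).
\]
Integrate over $\Omega_r$, $r\ge R_0$. Since $\Phi=c_j$ on $\Gamma_j$ and
$\int_{\Gamma_j}x^\perp\cdot n\,ds=0$, we obtain $\overline{v_rv_\theta}(r)=0$. By
compactness of traces, $m_k(r)=o(J_k^2)$ locally uniformly in $r$. Also
$\ell_k(r)=O(J_k)$ locally uniformly, and
$\int_{R_0}^{2R_0}r^2\overline{\omega_k}\,dr=O(J_k)$. Integrating \eqref{torque} with
respect to $\rho\in(R_0,2R_0)$, we get $(2+\kappa)\ell_k(R_k)=o(J_k^2)$.
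\end{proof}

\section{Obtaining a contradiction}\label{S5}

The plan is as follows. The energy identity shows that the numbers $c_0,\dots,c_N$ are not
all equal. The same identity with a weight $g(\Phi_k)$ shows that steep truncations of
$\Phi$, taken just below the largest of these numbers, have bounded Dirichlet integrals.
In the limit we get a nonconstant characteristic function of class $W^{1,2}_\loc$, which is
impossible.

\begin{lem}\label{Lkey}
We have $\sum_{j=1}^Nc_j\F_j=-1$. Further, let $g:\R\to[0,1]$ be smooth, nondecreasing and
constant near each of $c_0,\dots,c_N$, and let $G'=g$. Then
\begin{equation}\label{key}
\int_\Omega|\nabla g(\Phi)|^2\,dx\le2\,\|g'\|_{L^\infty}\Big|\sum_{j=0}^NG(c_j)\F_j\Big| .
\end{equation}
\end{lem}

\begin{proof}
Since $\sum_{j=0}^N\F_j=0$, we may assume that $G(0)=0$.

\textsc{Step 1.} Take $\e>0$ such that $g$ is constant on each interval $[c_j-\e,c_j+\e]$.
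Choose $h$ and $\rho$ by Lemma~\ref{Lgood}, and let $E\Subset\Omega$ be the domain bounded
by the curves $\Gamma_j^h$ and $S_\rho$. Define
\[
\zeta_k=\begin{cases}
g(\Phi_k)&\text{in }E,\\
g(c_j)&\text{between }\Gamma_j\text{ and }\Gamma_j^h,\\
g(0)&\text{for }r\ge\rho,
\end{cases}
\]
and define $\zeta$ in the same way with $\Phi$ in place of $\Phi_k$. For large $k$ the
traces on $\partial E$ match, so $\zeta_k\in W^{1,2}(\Omega_{R_k})$.

We test with $\zeta_kw_k$. More precisely, we take $\eta=g(0)w_k$ in \eqref{trunc}, and we
multiply \eqref{PR} by $(\zeta_k-g(0))w_k\in W^{1,2}_0(\Omega_{R_k})$. The pressure term is
\[
\int_EP_k\,w_k\cdot\nabla\zeta_k\,dx=J_k^2\int_Ew_k\cdot\nabla G_1(\Phi_k)\,dx,
\qquad G_1'(s)=sg'(s).
\]
It vanishes, because $G_1(\Phi_k)$ is constant on each component of $\partial E$ and $w_k$
has zero flux through each of them. Since $U_k^\perp\cdot w_k=\lambda_kb_k^\perp\cdot w_k$,
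and since the terms containing $f$ and $\curl A$ separately are $O(J_k)$, we obtain
\begin{equation}\label{test}
\int_{\Omega_{R_k}}\zeta_k(\curl w_k)^2\,dx+X_k+Y_k=O(J_k),
\end{equation}
where
\[
X_k=-\int_E\omega_kw_k^\perp\cdot\nabla\zeta_k\,dx,\qquad
Y_k=\lambda_k\int_{\Omega_{R_k}}\zeta_k\,\omega_k\,b_k^\perp\cdot w_k\,dx .
\]

\textsc{Step 2.} We claim that
\begin{equation}\label{Y}
J_k^{-2}Y_k\to\sum_{j=1}^NG(c_j)\F_j .
\end{equation}
In $L^2(\Omega_\rho)$ we have $\omega_k/J_k\rightharpoonup\curl v$ and
$\zeta_kb_k^\perp\cdot v_k\to\zeta\,b^\perp\cdot v$, where $b=A-\beta x^\perp$. By
\eqref{Euler}, the contribution of $\Omega_\rho$ to $J_k^{-2}Y_k$ tends to
$\int_{\Omega_\rho}\zeta\,b\cdot\nabla\Phi\,dx$.

Put $Z=G(\Phi)$ in $E$, and $Z=G(c_j)+g(c_j)(\Phi-c_j)$ between $\Gamma_j$ and
$\Gamma_j^h$. By \eqref{good}, $Z\in W^{1,3/2}(\Omega_\rho)$ and
$\nabla Z=\zeta\nabla\Phi$. Moreover, $Z=G(c_j)$ on $\Gamma_j$ and $Z=g(0)\Phi$ on
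$S_\rho$. Since $\dv b=0$,
\[
\int_{\Omega_\rho}\zeta\,b\cdot\nabla\Phi\,dx
=\sum_{j=1}^NG(c_j)\F_j+2\pi\kappa\,g(0)\,\overline\Phi(\rho).
\]
By \eqref{outer} and Lemma~\ref{Lcirc}, the contribution of the annulus $\rho<r<R_k$ tends
to $-2\pi\kappa\,g(0)\,\overline\Phi(\rho)$. This proves \eqref{Y}.

For $g\equiv1$ we have $X_k=0$, and \eqref{test}, \eqref{Y} give $\sum c_j\F_j=-1$. In
particular, some $c_j\ne0$. Since $\Phi$ has zeros on almost all large circles, it is not
constant, and \eqref{Euler} implies $\lambda>0$.

\textsc{Step 3.} By \eqref{PR},
\[
-\lambda_k\omega_kw_k^\perp=J_k^2\nabla\Phi_k-\nabla^\perp\omega_k
+(\lambda_k\omega_kb_k^\perp-f).
\]
The integral of $\nabla^\perp\omega_k\cdot\nabla\zeta_k$ over $E$ is zero, because
$\zeta_k$ is constant on each component of $\partial E$. The field in parentheses is
$O(J_k)$ in $L^2(E)$, because $A$ is bounded on $E$. Hence Young's inequality gives
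\[
\lambda_kX_k\ge\frac{J_k^2}{2}\int_Eg'(\Phi_k)|\nabla\Phi_k|^2\,dx-C,
\]
with $C$ independent of $k$. The first term in \eqref{test} is nonnegative, and
$0<\lambda\le1$. Therefore, by \eqref{Y},
\[
\limsup_{k\to\infty}\int_Eg'(\Phi_k)|\nabla\Phi_k|^2\,dx
\le2\Big|\sum_{j=0}^NG(c_j)\F_j\Big| .
\]
By lower semicontinuity, \eqref{key} holds with $E$ in place of $\Omega$. Its right-hand
side does not depend on $E$, so we can let $h\to0$ and $\rho\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Papriori}]
Let $c^*=\max\{c_0,\dots,c_N\}$. By Lemma~\ref{Lkey}, not all of $c_0,\dots,c_N$ equal
$c^*$. For small $t>0$ choose a smooth nondecreasing function $g_t$ with
\[
g_t(s)=0\ \text{ for }s\le c^*-2t,\qquad g_t(s)=1\ \text{ for }s\ge c^*-t,\qquad g_t'\le2/t .
\]
Let $G_t$ be its primitive vanishing near $-\infty$. Then $0\le G_t(c_j)\le2t$ for all $j$,
and \eqref{key} gives
\[
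\int_\Omega|\nabla g_t(\Phi)|^2\,dx\le8\sum_{j=0}^N|\F_j| .
\]
As $t\to0$, the functions $g_t(\Phi)$ converge to the characteristic function $\chi$ of
the set $\{\Phi\ge c^*\}$, pointwise and hence weakly in $W^{1,2}_\loc(\overline\Omega)$.
Since $\Omega$ is connected, $\chi$ is constant.

We show that $\chi=\lim_{t\to0}g_t(c_j)$ for every $j=0,\dots,N$. For $j\ge1$ this follows
by taking traces on $\Gamma_j$. For $j=0$, apply \eqref{curves} to
$\varphi_t=g_t(\Phi)-\chi$ in the annulus $R_0<r<2R_0$. The right-hand side tends to zero,
because $\varphi_t\to0$ in $L^2$ and $\nabla\varphi_t$ is bounded in $L^2$. The left-hand
side is at least $R_0|g_t(0)-\chi|^2$, because $\Phi$ has a zero on almost every circle.

But $g_t(c_j)\to1$ if $c_j=c^*$, and $g_t(c_j)\to0$ if $c_j<c^*$. Both cases occur, which
is a contradiction.
\end{proof}

\section{Behaviour at infinity}\label{S6}

\subsection{Decay of the vorticity}

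We treat the truncated problems and the exterior problem together. Let $R\in(2R_0,\infty]$,
and let $Q=\{R_0<r<R\}$. We make the following assumptions.

\medskip\noindent
(H) \ The field $u=\sigma+w$, $w=\nabla^\perp\psi$, is smooth in $\overline Q$, and
$\omega=\curl u$ satisfies
\begin{equation}\label{vort2}
\Delta\omega=u\cdot\nabla\omega-\alpha\,\partial_\theta\omega .
\end{equation}
Further, $\|\nabla w\|_{L^2(Q)}+\|w\|_{C^2(\{R_0\le r\le R_0+2\})}\le K$. If $R<\infty$,
then $\omega=0$ and $w\cdot n=0$ on $S_R$.

\medskip\noindent
In this subsection the constants depend only on $K,R_0,\alpha,\kappa$, and not on $R$.
Integrals without a specified domain are taken over $Q$.

\begin{lem}\label{Lgrowth}
Under assumptions {\rm(H)} we have $|u|\le Cr^{1/4}$. Moreover, for $|x|\ge R_0+2$,
\begin{equation}\label{local}
|\omega(x)|+|x|^{-1}|\nabla\omega(x)|\le C|x|\,\|\omega\|_{L^2(Q_1(x))},
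\end{equation}
where $Q_s(x)=\{y\in Q:|y-x|<s\}$.
\end{lem}

\begin{proof}
The bound on $\nabla w$ gives $|\overline w(r)|\le C\sqrt{\ln r}$. Let $r=|x|\ge R_0+2$. The
Sobolev--Poincar\'e inequality on dyadic annuli yields
\[
\|u\|_{L^{10}(Q_2(x))}\le Cr^{1/5}\sqrt{\ln r}\le Cr^{1/4}.
\]
We now use local elliptic estimates. Near $S_R$ we use their versions for the Dirichlet
problem, which hold uniformly in $R$. Since
$\Delta\omega=\dv\big(\omega(u-\alpha x^\perp)\big)$, and the field under the divergence is
$O(r)$ in $L^{3/2}(Q_2(x))$, we get
\[
\|\omega\|_{L^6(Q_1(x))}\le Cr .
\]
Interpolation with $\|\omega\|_{L^2}\le C$ gives $\|\omega\|_{L^{12/5}(Q_1(x))}\le Cr^{1/4}$.
As $12/5>2$, the equation $\Delta\psi=\omega$ implies $|u(x)|\le Cr^{1/4}$. Finally, the
drift in \eqref{vort2} is $O(r)$, and it becomes bounded when $Q_{1/r}(x)$ is rescaled to
unit size. This gives \eqref{local}.
\end{proof}

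\begin{lem}\label{Lweight}
Assume {\rm(H)}. Let $\eta(r)\ge0$ and $\mu(r)\ge0$ be Lipschitz functions vanishing at
$R_0$. If $R=\infty$, suppose that they and their derivatives decay faster than any power
of $r$. Then
\begin{align}
\int\eta^2|\nabla\omega|^2\,dx&\le\int\big(4|\eta'|^2+2\eta|\eta'||u|\big)\omega^2\,dx,
\label{w1}\\
\alpha^2\int\mu^2(\partial_\theta\omega)^2\,dx&\le
\int\big(\mu|u|+2|\mu'|\big)^2|\nabla\omega|^2\,dx .\label{w2}
\end{align}
\end{lem}

\begin{proof}
We multiply \eqref{vort2} by $\eta^2\omega$ and by $\mu^2\partial_\theta\omega$, and
integrate by parts. There are no boundary terms: if $R<\infty$, then
$\omega=\partial_\theta\omega=0$ on $S_R$, and if $R=\infty$, then $u,\omega,\nabla\omega$
grow at most polynomially by Lemma~\ref{Lgrowth}. The integrals of
$\eta^2\partial_\theta(\omega^2)$ and $\mu^2\partial_\theta|\nabla\omega|^2$ vanish. Hence
\begin{align*}
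\int\eta^2|\nabla\omega|^2\,dx&=\int\eta\eta'\big(u_r\omega^2-2\omega\,\partial_r\omega\big)\,dx,\\
\alpha\int\mu^2(\partial_\theta\omega)^2\,dx
&=\int\mu\,\partial_\theta\omega\,\big(\mu\,u\cdot\nabla\omega+2\mu'\partial_r\omega\big)\,dx .
\end{align*}
It remains to apply the Cauchy inequality.
\end{proof}

\begin{prop}\label{Pdecay}
Assume {\rm(H)}, and suppose that $\omega$ has a zero on every circle $S_r$, $R_0<r<R$. Then
\[
|\omega|\le Ce^{-\delta r},\qquad|u-u_0|\le C/r\qquad\text{in }Q
\]
for some $\delta>0$ and some constant vector $u_0$. If $R<\infty$, then $u_0=0$. If
$R=\infty$, then $u-u_0$ satisfies \eqref{As}.
\end{prop}

\begin{proof}
\textsc{Step 1.} Suppose that $|u|\le Cr^q$, where $q=\frac14$ or $q=0$. We claim that
\begin{equation}\label{stretch}
|\omega|\le C\exp(-\delta r^{1-3q})\quad\text{for some }\delta>0 .
\end{equation}
Let $\chi(r)$ be a smooth cut-off function, equal to $0$ for $r\le R_0$ and to $1$ for
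$r\ge R_0+1$. For $0<\delta\le1$ and $L>0$ put
\[
\eta=\chi\,\min\big\{\exp(\delta r^{1-3q}),\,L\exp(-\delta r^{1-3q})\big\},\qquad
\mu=r^{-q}\eta .
\]
For $r>R_0+1$ we have $|\eta'|\le\delta r^{-3q}\eta$, and therefore
\[
4|\eta'|^2+2\eta|\eta'||u|\le C\delta\mu^2,\qquad\mu|u|+2|\mu'|\le C\eta .
\]
For $r<R_0+1$ all integrands are bounded by (H). Since $\omega$ has a zero on $S_r$,
Wirtinger's inequality gives
\[
\int_0^{2\pi}\omega^2\,d\theta\le4\int_0^{2\pi}(\partial_\theta\omega)^2\,d\theta .
\]
Combining it with \eqref{w2} and then with \eqref{w1}, we find
\[
\int\mu^2\omega^2\,dx\le C\int\eta^2|\nabla\omega|^2\,dx+C
\le C\delta\int\mu^2\omega^2\,dx+C,
\]
with constants independent of $\delta$ and $L$. Fix $\delta$ so small that the last
integral can be absorbed, and let $L\to\infty$. Then
\[
\int r^{-2q}\exp(2\delta r^{1-3q})\,\omega^2\,dx\le C .
\]
By \eqref{local} this implies \eqref{stretch}, with a smaller $\delta$.

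\textsc{Step 2.} By Lemma~\ref{Lgrowth}, Step~1 applies with $q=\frac14$. Normalize $\psi$ by
$\overline\psi(R_0)=0$, and extend $\widetilde\psi=\chi\psi$ by zero to $B_{R_0}$. Then
$\widetilde\omega=\Delta\widetilde\psi$ satisfies
$|\widetilde\omega|\le C\exp(-\delta r^{1/4})$.

Let $R<\infty$. Then $\widetilde\psi$ is constant on $S_R$. The Green function of the disc
satisfies $|\nabla_x\mathcal G(x,y)|\le1/(\pi|x-y|)$, as its explicit formula shows. Hence
\[
|\nabla\widetilde\psi(x)|\le\frac1\pi\int_{B_R}\frac{|\widetilde\omega(y)|}{|x-y|}\,dy
\le\frac C{1+|x|}.
\]
Let $R=\infty$. Then the field
\[
\nabla^\perp\widetilde\psi(x)-\frac1{2\pi}\int_{\R^2}\frac{(x-y)^\perp}{|x-y|^2}\,
\widetilde\omega(y)\,dy
\]
is harmonic in $\R^2$ and is $O(r^{1/4})$. So it is a constant $u_0$, and $|u_0|\le C$, as
one sees at $x=0$. Expanding the kernel, we obtain the first relation in \eqref{As} for
$u-u_0$, with $\gamma=\frac1{2\pi}\int_{\R^2}\widetilde\omega\,dy$.

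In both cases $|u-u_0|\le C/r$, so $u$ is bounded. A second application of Step~1, now with
$q=0$, gives the exponential decay of $\omega$.
\end{proof}

\subsection{The existence theorem}

\begin{proof}[Proof of Theorem~\ref{T1}]
Fix $R\ge R_1$. By the Riesz theorem, \eqref{trunc} can be written as
$w=T(\lambda,\beta,w)$. The map $T:\Lambda\times H_R\to H_R$ is continuous. It is compact,
since $\omega U^\perp$ is bounded in $L^{3/2}(\Omega_R)$ on bounded sets and the natural map
from $L^{3/2}(\Omega_R)$ to the dual of $H_R$ is compact. The map $T(0,0,\cdot)$ is
constant. By Proposition~\ref{Papriori} and the Leray--Schauder theorem, \eqref{trunc} has a
solution $w_R$ for $(\lambda,\beta)=(1,\alpha)$, and $\|\nabla w_R\|_{L^2(\Omega_R)}\le C$.

By \eqref{vort} and interior regularity, $u_R=A+w_R$ satisfies (H) with $K$ independent of
$R$. Lemma~\ref{Lzero} and Proposition~\ref{Pdecay} give
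\[
|u_R|\le C/r,\qquad|\curl u_R|\le Ce^{-\delta r}\qquad(R_0\le r\le R),
\]
uniformly in $R$. Along a sequence $R\to\infty$, the fields $u_R$ converge to a field $u$,
weakly in $W^{1,2}_\loc(\overline\Omega)$ and smoothly on compact subsets of
$\{r\ge R_0\}$. The limit satisfies \eqref{rot} for some $P$. Thus it is a weak solution of
\eqref{NS} with \eqref{D}, and $|u|\le C/r$. It also satisfies (H) with $R=\infty$, and its
vorticity has a zero on every circle $S_r$, $r\ge R_0$. Proposition~\ref{Pdecay} now gives
\eqref{As}.
\end{proof}

\subsection{Arbitrary solutions with finite Dirichlet integral}

\begin{proof}[Proof of Theorem~\ref{T2}]
The solution satisfies (H) with $R=\infty$, and $\kappa\ge-1$. By
Proposition~\ref{Pdecay}, it suffices to show that $\omega$ has a zero on every circle
$S_\rho$, $\rho>R_0$.

We first check that $\omega\to0$ at infinity. Apply Lemma~\ref{Lweight} with
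$\mu=\chi(r)(1-r/L)_+$ and $\eta=r^{1/4}\mu$. Since $|u|\le Cr^{1/4}$, inequality
\eqref{w1} gives $\int r^{1/2}|\nabla\omega|^2\,dx<\infty$ in the limit $L\to\infty$. Then
\eqref{w2} gives $\partial_\theta\omega\in L^2(Q)$. As $\omega\in L^2(Q)$ too, the maximum of
$|\omega|$ over $S_r$ tends to zero along a sequence of radii $r\to\infty$. By the maximum
principle for \eqref{vort2}, $\omega\to0$ uniformly.

Suppose that $\omega>0$ on $S_\rho$; the case $\omega<0$ is the same. For a regular value
$s\in(0,\min_{S_\rho}\omega)$, the set
\[
D_s=B_\rho\cup\{x:\ |x|\ge\rho,\ \omega(x)>s\}
\]
is bounded and has a smooth boundary. By \eqref{rot},
\[
\nabla\omega-\omega(u-\alpha x^\perp)=-\nabla^\perp P\qquad\text{for }r>R_0,
\]
and this field has zero flux through $\partial D_s$. Hence
\[
0<\int_{\partial D_s}|\nabla\omega|\,dl=-2\pi\kappa s\le2\pi s .
\]
This is already impossible if $\kappa\ge0$. In general, let $M(s)$ be the area of $D_s$. By
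Sard's theorem, the isoperimetric inequality and the coarea formula,
\[
4\pi M(s)\le\int_{\partial D_s}|\nabla\omega|\,dl\int_{\partial D_s}\frac{dl}{|\nabla\omega|}
\le-2\pi sM'(s)
\]
for almost all such $s$. Since $M$ is nonincreasing, it follows that $s^2M(s)$ is
nonincreasing. So $s^2M(s)$ stays away from zero as $s\to0$. This contradicts
$\omega\in L^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1}]
In both cases all fluxes vanish. Thus Theorem~\ref{T1} gives existence, and
Theorem~\ref{T2} shows that every solution satisfies \eqref{As}. By \eqref{local} and
\eqref{rot}, the function $P$ tends exponentially fast to a constant, which we take to be
zero.

(i) Extend $u$ by $V$ into the bodies, where then $\omega=2\alpha$. Multiply \eqref{rot} by
$u-V$, integrate over $\Omega_\rho$ and let $\rho\to\infty$. The boundary terms disappear,
and $\int_\Omega\omega(\omega-2\alpha)\,dx=0$. Therefore
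\[
4\pi\alpha\gamma=2\alpha\int_{\R^2}\omega\,dx=\int_{\R^2}\omega^2\,dx>0 .
\]

(ii) Multiply \eqref{rot} by $u$ and integrate over $\Omega_\rho$. As $\rho\to\infty$,
\[
\int_{\Omega_\rho}\omega^2\,dx=-\alpha\int_{\Omega_\rho}\omega\,x\cdot u\,dx+o(1)
=-2\pi\alpha\rho^2\,\overline{u_ru_\theta}(\rho)+o(1).
\]
The right-hand side tends to zero, because $u_r=O(r^{-2})$ and $u_\theta=O(r^{-1})$. Hence
$\omega=0$. The extension of $u$ by zero is then harmonic in $\R^2$ and vanishes at
infinity, so $u=0$.
\end{proof}

\end{document}
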